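\documentclass[11pt,draftcls,onecolumn]{IEEEtran}
\usepackage{amssymb,amsmath,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\mmse}{\operatorname{mmse}}
\allowdisplaybreaks[1]
\begin{document}
\title{The Capacity Region of the Two Phase Gaussian Bi-Directional Relay Channel at High SNR}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two half-duplex terminals exchange messages by transmitting simultaneously to a relay, which then broadcasts to both. Kim, Mitran and Tarokh found the capacity region of this protocol when the relay must decode both messages. Without that requirement their inner and outer bounds differ.

We determine the Gaussian capacity region, with an unrestricted relay and optimized phase durations, whenever both links have a signal-to-noise ratio (SNR) of at least 30 dB. For links of equal strength, 14 dB suffices. The contribution is a converse that exactly matches nested lattice coding. In particular, the constant $1/2$ in the lattice rate $\log(1/2+\mathrm{SNR})$ is optimal in this range.

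Finally, for equal links of arbitrary strength, we show that the cut-set bound is never attained and that decode-and-forward is never optimal. Below 3.46 dB, time sharing between decode-and-forward and lattice coding is also strictly suboptimal.
\end{abstract}

\section{Introduction}
Suppose that terminals $1$ and $2$ each have a message for the other and are assisted by a half-duplex relay. In the multiple access broadcast (MABC) protocol, both terminals transmit for a fraction $\Delta$ of the time and the relay transmits for the remainder.

Kim, Mitran and Tarokh \cite[Thm.~2]{KMT} characterized the rates of this protocol when the relay decodes both messages. If the two Gaussian links have SNRs $P_1,P_2$ and $C(x):=\log(1+x)$, their region is
\begin{gather}
R_1\le\min\{\Delta C(P_1),(1-\Delta)C(P_2)\},\qquad
R_2\le\min\{\Delta C(P_2),(1-\Delta)C(P_1)\},\label{cut}\\
R_1+R_2\le\Delta C(P_1+P_2).\label{df}
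\end{gather}
They remarked that, for an unrestricted relay, \eqref{cut}--\eqref{df} is an inner bound and the cut-set bound \eqref{cut} is an outer bound.

The inner bound has since been enlarged. Wilson {\em et al.}\ \cite{WNPS} let the relay decode a sum of lattice codewords. For equal SNRs $P$, this replaces the uplink rate $\frac12C(2P)$ by $\log(\frac12+P)$. Nam, Chung and Lee \cite{NCL} came within half a bit per real dimension of the cut-set bound for all SNRs, and left the exact capacity open. Zhu and Gastpar \cite{ZG} obtained a curve of rate pairs by scaling the lattices of compute-and-forward \cite{NG11}. Compression at the relay \cite{GTN} and superposition of Gaussian and lattice codes \cite{ZV} have also been studied. We know of no earlier outer bound below the cut-set bound for this channel, and \cite{WNPS} records the conjecture that the cut-set value is achievable.

In this paper, we prove that the curve of Zhu and Gastpar gives the exact capacity region of the MABC protocol at high SNR. No structure is assumed for the codes or the relay. We also disprove the conjecture just mentioned at every SNR, and we show that the known formulas fail at low SNR. We do not determine the capacity at low or intermediate SNR, and we do not treat the three and four phase protocols of \cite{KMT}.

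The converse borrows two ideas from work on the one-way relay channel. One is to control the information that the relay forwards about its own noise, using concentration of measure, reverse hypercontractivity or optimal transport \cite{WBO,LO,BWO}. The other is the auxiliary receiver \cite{GN,EGN}. The new step is to choose auxiliary receivers for which lattice codes meet the resulting bound with equality, and then to cancel the error terms by applying that bound twice.

Section \ref{sec:pre} contains the model and the tools. Section \ref{sec:main} establishes the capacity region, and Section \ref{sec:low} treats arbitrary SNR.

\section{Preliminaries}\label{sec:pre}
\subsection{Notation and Definitions}
Logarithms are natural and $\{i,j\}=\{1,2\}$. We use the Gaussian model of \cite[Sec.~IV]{KMT}. The complex gains are reciprocal and known to all nodes, and every node has the same average power in the phase in which it transmits. The link between terminal $i$ and the relay therefore has the same SNR $P_i>0$ in both directions. Put $P:=\min_iP_i$ and $\bar P:=\max_iP_i$.

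A block has $N$ complex channel uses, of which $n/2$ form the first phase. After rotation and scaling, the relay receives
\[
Y=X_1+X_2+Z\in\mathbb R^n,\qquad Z\sim\N(0,I),\qquad \Ex|X_i|^2\le nP_i .
\]
The codewords $X_1,X_2$ are independent and finite valued. We write $X:=(X_1,X_2)$ and subtract the means, which changes no mutual information. In the second phase the relay sends an arbitrary function $X_{\sf r}$ of $Y$. Terminal $i$ receives $U_i$ and decodes from $U_i$ and its own message.

A pair $(R_1,R_2)$ is achievable with duration $\Delta$ if independent uniform messages of these rates can be exchanged with vanishing error probability and $n/(2N)\to\Delta$. The capacity region $\mathcal C$ is the closure of the union of these pairs over $\Delta\in[0,1]$.

Define $\phi\in(0,\pi/2)$ by
\[
\cos^2\phi=\frac{P_1P_2}{(1+P_1)(1+P_2)} .
\]
For $\theta\in[0,\phi]$, put $\theta_1:=\theta$, $\theta_2:=\phi-\theta$, and
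\[
\ell_i(\theta):=\log\big((1+P_i)\cos^2\theta_i\big),\qquad
t_i:=\tan\theta_i,\qquad \tau:=t_1+t_2,\qquad \mu_i:=t_j/\tau .
\]

Let $K=\sum_lk_l^2$ be a positive semidefinite quadratic form on $\mathbb R^2$, written as a sum of squares of linear forms. The {\em observation} $O(K)$ is the collection $(k_l(X)+Z_l)_l$, where the $Z_l$ are independent standard Gaussian vectors. Up to statistical equivalence it depends only on $K$. Forms add when observations are combined, and $O(K)$ can be generated from $O(K')$ if $K\preceq K'$. Unless stated otherwise, the noise is {\em fresh}, meaning independent of all other variables.

We write $\mmse(L|Q):=\Ex|L-\Ex[L|Q]|^2$. The {\em error matrix} $E$ given $Q$ has entries
$E_{LT}:=\frac1n\Ex\langle L-\Ex[L|Q],T-\Ex[T|Q]\rangle$, where $L$ and $T$ range over a basis of linear forms in $X$.

\subsection{Basic Results}
We use two classical facts. Talagrand's inequality \cite{Tal} states that $W_2^2(\mathsf P,\mathsf G)\le2\sigma^2D(\mathsf P\|\mathsf G)$ for any Gaussian law $\mathsf G$ with covariance $\sigma^2I$, where $W_2$ is the quadratic Wasserstein distance. Costa's inequality \cite{Costa} states that $\exp(\frac2nh(T+\sqrt t\,Z'))$ is concave in $t>0$ for fresh standard Gaussian $Z'$. Taking its perspective function and then a logarithm shows that
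\begin{equation}\label{costa}
v\mapsto h(\sqrt{1-v}\,T+\sqrt v\,Z')\quad\text{is concave on }(0,1).
\end{equation}

The next lemma is known; see \cite{PP,RPD}.
\begin{lemma}\label{concave}
For any $Q$, the function $f(K):=\frac1nI(X;O(K)|Q)$ is concave. If $K\succ0$ and $E$ is the error matrix given $(Q,O(K))$, then
\[
f(K')\le f(K)+\tfrac12\tr E(K'-K)\qquad\text{for all }K'\succeq0 .
\]
The same holds for observations of a single vector.
\end{lemma}
\begin{IEEEproof}
Let $\Phi$ be the posterior covariance of $X$, and let $\tilde H=H\otimes I_n$. By \cite{PV} and \cite[Thm.~2]{PP}, the first two derivatives of $f$ in the direction $H$ are $\frac1{2n}\Ex\tr\Phi\tilde H$ and $-\frac1{2n}\Ex\tr(\Phi^{1/2}\tilde H\Phi^{1/2})^2\le0$. Continuity covers singular forms.
\end{IEEEproof}

The following is an instance of the shifted chain rule of Altschuler and Chewi \cite{AC}.
\begin{lemma}\label{shift}
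Let $\mathsf G=\N(0,vI)$ with $v>0$. For laws $\mathsf P,\mathsf P',\mathsf R$ on $\mathbb R^n$,
\[
D(\mathsf P'*\mathsf G\,\|\,\mathsf R*\mathsf G)\le D(\mathsf P\|\mathsf R)+W_2^2(\mathsf P,\mathsf P')/(2v).
\]
\end{lemma}
\begin{IEEEproof}
Let $(A,A')$ be an optimal coupling of $\mathsf P$ and $\mathsf P'$. Let $\tilde A\sim\mathsf R$, and let $G\sim\mathsf G$ be fresh. By the chain rule and convexity, the divergence of $(A,A'+G)$ from $(\tilde A,\tilde A+G)$ is at most $D(\mathsf P\|\mathsf R)+\Ex|A-A'|^2/(2v)$. Now discard the first components.
\end{IEEEproof}

The next lemma compares a fresh observation with a stronger one whose noise is partly revealed. The case $c=b$ is an entropic form of Gaussian reverse hypercontractivity (compare \cite{LO}).
\begin{lemma}\label{slack}
Let $L$ be a linear form in $X$, and let $B=\beta L+Z_B$ with $Z_B$ standard Gaussian and independent of $X$. Let $Q$ be arbitrary; it may depend on $Z_B$. If $0<c\le b<\beta^2$ and $\lambda=b/(\beta^2-b)$, then
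\[
I(X;O(cL^2)|Q)\le I(X;B|Q)+\lambda I(Z_B;X,Q)-\tfrac12(b-c)\mmse(L|B,Q).
\]
\end{lemma}
\begin{IEEEproof}
Put $\alpha^2=b/\beta^2$, so that $\lambda=\alpha^2/(1-\alpha^2)$. First let $c=b$, and fix values of $X$ and $Q$. Let $\mathsf P$ be the law of $\alpha B$ given both, let $\mathsf R$ be its law given $Q$ alone, and let $\mathsf P'=\N(\sqrt b\,L,\alpha^2I)$. Lemma \ref{shift} with $v=1-\alpha^2$ and Talagrand's inequality give
\[
D\big(\N(\sqrt b\,L,I)\,\|\,\mathsf R*\mathsf G\big)\le D(\mathsf P\|\mathsf R)+\lambda D(\mathsf P\|\mathsf P').
\]
The mean of the left side is at least $I(X;O(bL^2)|Q)$. The mean of the right side is $I(X;B|Q)+\lambda I(Z_B;X,Q)$.

Now let $c<b$ and $\delta=(b-c)/k$ for an integer $k$. By adjoining fresh noise and rotating, split $B$ into observations $B_0,\dots,B_k$ of $L$ with mutually independent noises $Z_0,\dots,Z_k$. Give $B_0$ the SNR $c/\alpha^2$ and each of the others the SNR $\delta/\alpha^2$. Apply the first case to each $B_l$, conditioning on $Q_l=(Q,B_0,\dots,B_{l-1})$, and add the inequalities.

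By the chain rule, the terms $I(X;B_l|Q_l)$ sum to $I(X;B|Q)$, and the terms $I(Z_l;X,Q_l)$ sum to $I(Z_B;X,Q)$. The left side for $l=0$ is $I(X;O(cL^2)|Q)$. For $l\ge1$, Lemma \ref{concave} with $K'=0$ gives
\[
I(X;O(\delta L^2)|Q_l)\ge\tfrac\delta2\mmse(L|Q_l,O(\delta L^2))\ge\tfrac\delta2\mmse(L|B,Q,O(\delta L^2)).
\]
Let $k\to\infty$. Since $L$ is finite valued, the last error tends to $\mmse(L|B,Q)$.
\end{IEEEproof}

\subsection{Protocols}\label{sec:prot}
Call a pair of uplink rates $(\ell_1,\ell_2)$, measured per complex use of the first phase, {\em computable} if the relay can reliably decode a function of the two messages that is one-to-one in each message when the other is fixed. The relay can index a random codebook by the value of this function. Terminal $j$ then has only $e^{NR_i}$ candidate codewords. As in \cite{KMT,NCL}, it follows that $\mathcal C$ contains every pair with
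\begin{equation}\label{ach}
0\le R_i\le\min\{\Delta\ell_i,(1-\Delta)C(P_j)\},\qquad i=1,2 .
\end{equation}

For $\theta\in[0,\phi]$, introduce the linear forms
\[
x_i:=\cos\theta_i\sqrt{1+1/P_i}\;X_i,\qquad L:=x_1+x_2,\qquad T:=t_2x_2-t_1x_1,
\]
and the quadratic form $\Pi:=X_1^2/P_1+X_2^2/P_2$. Put $\pi_i:=e^{-\ell_i(\theta)}$. Expanding, and using $(1-t_1t_2)\cos\theta_1\cos\theta_2=\cos\phi$, gives
\begin{gather}
\Pi=\pi_1x_1^2+\pi_2x_2^2,\qquad \Pi+(X_1+X_2)^2=L^2+T^2,\label{coord}\\
\tau x_2=T+t_1L,\qquad \tau x_1=t_2L-T,\qquad \mu_1t_1=\mu_2t_2.\label{coord2}
\end{gather}
Thus, for Gaussian inputs, $x_i$ has variance $e^{\ell_i(\theta)}$ and $L$ has conditional variance $1$ given $Y$.

Zhu and Gastpar \cite[Thm.~1 and its proof]{ZG} consider arbitrary positive scalings $x_i$ of the inputs. They show that the relay can decode the sum of two lattice points, each in one-to-one correspondence with a message, at any rates below
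$\frac12\log\big(\operatorname{Var}(x_i)/\operatorname{Var}(x_1+x_2|Y)\big)$
per real dimension, the variances being those for Gaussian inputs. Hence all rates below $(\ell_1(\theta),\ell_2(\theta))$ are computable.

\section{Performance Bounds}\label{sec:main}
\subsection{Capacity Region}
\begin{theorem}\label{cap}
Suppose that $P\ge1000$ or that $P^2\ge25\bar P$. The capacity region of the MABC protocol with an unrestricted relay is the set of nonnegative pairs satisfying
\begin{align*}
R_1&\le\min\big\{\Delta\log\big((1+P_1)\cos^2\theta\big),\ (1-\Delta)C(P_2)\big\},\\
R_2&\le\min\big\{\Delta\log\big((1+P_2)\cos^2(\phi-\theta)\big),\ (1-\Delta)C(P_1)\big\}
\end{align*}
for some $\Delta\in[0,1]$ and $\theta\in[0,\phi]$.
\end{theorem}

{\em Remark:} If $P_1=P_2=P\ge25$, the largest equal rate is attained at $\theta=\phi/2$. It equals
\[
\frac{\log(\frac12+P)\,\log(1+P)}{\log(\frac12+P)+\log(1+P)} .
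\]

The converse follows from an outer bound for each fixed $\Delta$. Let $\delta_i:=(1-\Delta)C(P_j)-R_i\ge0$ denote the unused downlink rates.

\begin{theorem}\label{outer}
Let $P\ge25$. If $(R_1,R_2)$ is achievable with duration $\Delta$, then for every $\theta\in[0,\phi]$,
\begin{equation}\label{ob}
\mu_1R_1+\mu_2R_2\le\Delta\big(\mu_1\ell_1(\theta)+\mu_2\ell_2(\theta)\big)+\omega\min\{\delta_1,\delta_2\}
\end{equation}
with $\omega=23\bar P/P^2$. If $P\ge1000$, then \eqref{ob} also holds with $\omega=0.51$.
\end{theorem}

{\em Remark:} For $P_1=P_2=P\ge25$ and $\Delta=\frac12$, the largest equal rate is the exchange capacity of \cite{WNPS}. By \eqref{ach} and \eqref{ob}, it lies between $\frac12\log(\frac12+P)$ and $\frac12\log(\frac12+P)+6/P^2$. The cut-set bound exceeds the lower value by about $1/(4P)$.

\begin{IEEEproof}[Proof of Theorem \ref{cap}]
{\em Achievability:} This was shown in Section \ref{sec:prot}.

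{\em Converse:} The stated region is closed, so consider a pair achievable with some duration $\Delta$. Either hypothesis gives $P\ge25$ and \eqref{ob} with $\omega\le0.92$. For all $\theta$,
\begin{equation}\label{floor}
\ell_i(\theta)\ge C(P)-2\log(1+1/P)\ge0.97\,C(P).
\end{equation}
By symmetry, assume $R_1/C(P_2)\ge R_2/C(P_1)$.

Suppose first that $0.92\,C(P_2)>0.97\,C(P)$. Then $P_1=P$ and $R_2\le R_1C(P)/C(P_2)\le0.97R_1$. By \eqref{cut} and \eqref{floor}, $R_1\le\Delta\ell_1(0)$ and $R_2\le\Delta\ell_2(0)$, so the pair lies in the region.

Otherwise, lengthen the first phase to $\Delta':=\Delta+\delta_1/C(P_2)=1-R_1/C(P_2)$. Both downlink constraints hold with $\Delta'$. Moreover, $\omega\delta_1\le0.97(\Delta'-\Delta)C(P)$, so \eqref{ob} and \eqref{floor} give
\[
\mu_1\big(R_1-\Delta'\ell_1(\theta)\big)+\mu_2\big(R_2-\Delta'\ell_2(\theta)\big)\le0\qquad\text{for all }\theta .
\]
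The endpoints yield $R_1\le\Delta'\ell_1(0)$ and $R_2\le\Delta'\ell_2(\phi)$. If $R_1\le\Delta'\ell_1(\phi)$, take $\theta=\phi$. If not, choose $\theta_0<\phi$ with $R_1=\Delta'\ell_1(\theta_0)$. For $\theta>\theta_0$ the first term above is nonnegative and $\mu_2>0$, so $R_2\le\Delta'\ell_2(\theta)$. Let $\theta$ decrease to $\theta_0$.
\end{IEEEproof}

\subsection{Outer Bound}
Theorem \ref{outer} rests on an inequality for the uplink alone. For any Markov chain $X\to Y\to U$, put
\[
r_i:=\tfrac1nI(X_i;U|X_j),\qquad \nu:=\tfrac1nI(Y;U|X).
\]
The quantity $\nu$ is the rate that $U$ spends on describing the noise.

\begin{theorem}\label{up}
Fix $\theta\in[0,\phi]$, and let $\Xi:=\sum_i\mu_i\big(r_i-\frac12\ell_i(\theta)\big)$.
\begin{itemize}
\item[(a)] If $P\ge25$, then $\Xi\le23\nu/P$.
\item[(b)] If $P\ge1000$, then $\Xi\le0.51\nu$. This remains true when $r_2$ is replaced in $\Xi$ by the larger quantity $\frac1nI(X_2;Y|X_1)$.
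\end{itemize}
\end{theorem}

\begin{IEEEproof}[Proof of Theorem \ref{outer}]
Fano's inequality gives $NR_i\le I(X_i;U_j|X_j)+o(N)$. Also,
\[
I(X_i;U_j|X_j)+I(Y;U_j|X)=I(X_{\sf r};U_j|X_j)\le(N-n/2)\,C(P_j).
\]
Hence
\begin{equation}\label{down}
I(Y;U_j|X)\le N\delta_i+o(N).
\end{equation}

For the first claim, let $U$ be the output of the stronger downlink. Each $U_j$ is stochastically degraded with respect to $U$, so $NR_i\le nr_i+o(N)$. Mutual information over a Gaussian channel is concave in the SNR and vanishes at zero \cite{GSV}. Applied to $X_{\sf r}$ given $X$, this gives $I(Y;U|X)\le(\bar P/P)I(Y;U_j|X)$ for both $j$. Now use \eqref{down} and Theorem \ref{up}(a).

For the second claim, use Theorem \ref{up}(b) with $U=U_2$, together with $NR_2\le I(X_2;Y|X_1)+o(N)$. This gives \eqref{ob} with $\delta_1$ in place of the minimum. Exchanging the terminals gives it with $\delta_2$.
\end{IEEEproof}

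\subsection{Uplink Inequality}
We now prove Theorem \ref{up}. Assume $\nu<\infty$ and $P\ge25$, and put
\[
u:=(1+P)/P^2\le1/24,\qquad p:=12u .
\]
Since $\tau=(1-t_1t_2)\tan\phi$ and $1+\tan^2\phi\le(1+1/P)^2$,
\begin{equation}\label{size}
\tau^2\le2u,\qquad \pi_i\le u,\qquad t_1t_2=\mu_1\mu_2\tau^2\le u/2 .
\end{equation}

{\em Step 1: Entropy deficits.} For $\Lambda\succeq\Pi$, define $F$ and $\Gamma$ by
\[
F(\Lambda):=\tfrac1nI(X;O(\Lambda-\Pi))=\tfrac12\log\frac{\det\Lambda}{\det\Pi}-\Gamma(\Lambda).
\]
Thus $\Gamma$ is the shortfall from the value for Gaussian inputs, whose posterior precision would be $\Lambda$.

The function $\Gamma$ is nonnegative and nondecreasing. To see this, apply to $O(\Lambda-\Pi)$ the linear estimator that is optimal for Gaussian inputs. The actual inputs are centered, independent and power constrained, so its error matrix is at most $\Lambda^{-1}$. For $\Lambda'\succeq\Lambda$, the maximum entropy bound therefore gives
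$F(\Lambda')-F(\Lambda)\le\frac12\log(\det\Lambda'/\det\Lambda)$. Finally, $\Gamma(\Pi)=0$.

For $s\ge\pi_i$, let $\Gamma_i(s):=\Gamma(sx_i^2+\pi_jx_j^2)$. Independence gives $\Gamma(sx_1^2+sx_2^2)=\Gamma_1(s)+\Gamma_2(s)$.

For $q\ge1$, let $\gamma(q):=\Gamma(L^2+qT^2)$. By \eqref{coord}, the observation defining $\gamma(q)$ is equivalent to $Y$ together with $O((q-1)T^2)$. Therefore
\[
\gamma(q)=\text{constant}-\tfrac1nh\big(\sqrt{1-1/q}\,T+\sqrt{1/q}\,Z'\,\big|\,Y\big).
\]
By \eqref{costa}, $\gamma$ is a convex function of $1/q$.

{\em Step 2: Auxiliary receivers.} Define
\[
\Lambda_i(s,q):=sL^2+q\tau^2x_j^2,\qquad \Lambda_0:=4uL^2+\tfrac43T^2,\qquad \frac1{q_i}:=\frac12-\frac{t_i^2}{1-p}.
\]
Since $t_i^2/(1-p)\le2u/(1-12u)\le\frac16$, we have $q_i\in[2,3]$. We claim that
\begin{gather}
\Pi\preceq\Lambda_0\preceq\Lambda_i(p,2)\preceq L^2+q_iT^2,\label{ord1}\\
\Pi\preceq\Lambda_i(3u/2,3)\preceq p(x_1^2+x_2^2).\label{ord2}
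\end{gather}
We use the fact that a positive semidefinite form $G$ satisfies
\[
G(y,z)\le\tfrac k{k-1}G(1,0)y^2+kG(0,1)z^2\qquad(k>1).
\]

In the coordinates $(L,T)$, we have $\Pi(1,0)=\sum_i\pi_i\mu_i^2\le u$, and $\Pi(0,1)\le1$ by \eqref{coord}. Taking $k=\frac43$ gives $\Pi\preceq\Lambda_0$. Next, \eqref{coord2} gives $T^2\preceq3t_i^2L^2+\frac32\tau^2x_j^2$, so $\Lambda_0\preceq(4u+4t_i^2)L^2+2\tau^2x_j^2\preceq\Lambda_i(p,2)$. The last part of \eqref{ord1} is the Cauchy--Schwarz inequality
\[
(T\pm t_iL)^2\le\Big(\frac1{q_i}+\frac{t_i^2}{1-p}\Big)\big(q_iT^2+(1-p)L^2\big).
\]
In the coordinates $(L,x_j)$, we have $\Pi(1,0)=\pi_i\le u$ and $\Pi(0,1)\le\tau^2$. Taking $k=3$ gives the first part of \eqref{ord2}. The second part follows from $L^2\preceq2(x_1^2+x_2^2)$ and $3\tau^2\le6u$.

Whenever $\Lambda_i(s,q)\succeq\Pi$, put
\[
\epsilon_i(s,q):=\tfrac12\log\frac{q\tau^2}{\pi_j}-\tfrac1nI\big(X_j;O(\Lambda_i(s,q)-\Pi)\big).
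\]
This is nonincreasing in $s$. In the coordinates $(x_1,x_2)$, the form $\Lambda_i(s,q)$ has determinant $sq\tau^2$, and its coefficient of $x_i^2$ is $s$. The chain rule $I(X_j;O)=I(X;O)-I(X_i;O|X_j)$ thus gives
\[
\epsilon_i(s,q)=\Gamma(\Lambda_i(s,q))-\Gamma_i(s).
\]

By \eqref{ord1}, $\epsilon_i(p,2)\le\gamma(q_i)-\Gamma_i(p)$. Convexity in $1/q$ and $\gamma\ge0$ give $\gamma(q_i)\le\gamma(2)+6t_i^2\gamma(3)/(1-p)$. As $\sum_i\mu_it_i^2=t_1t_2$, we obtain
\begin{equation}\label{e2}
\sum_i\mu_i\epsilon_i(p,2)\le\gamma(2)+\eta_0\gamma(3)-\sum_i\mu_i\Gamma_i(p),
\end{equation}
where
\[
\eta_0:=\frac{6t_1t_2}{1-p}\le\frac{12u}{1-12u}\,\mu_1\mu_2\le\mu_1\mu_2 .
\]
By \eqref{ord2},
\begin{equation}\label{e3}
\epsilon_i(p,3)\le\epsilon_i(3u/2,3)\le\Gamma_1(p)+\Gamma_2(p).
\end{equation}

{\em Step 3: Cancellation of the deficits.} For $q\in\{2,3\}$, let $W_i$ be an observation with form $\Lambda_i(p,q)-\Pi$, and define
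\[
S(q):=\sum_i\mu_i\big(r_i+\tfrac1nI(X_j;W_i)\big)-F(L^2+qT^2).
\]
Since $F(L^2+qT^2)=\frac12\log\big(q\tau^2/(\pi_1\pi_2)\big)-\gamma(q)$, we have the identity
\[
\Xi=S(q)-\gamma(q)+\sum_i\mu_i\epsilon_i(p,q).
\]
Suppose we can show that, with $\eta_1\ge0$,
\begin{equation}\label{need}
S(2)\le\lambda_2\nu+\eta_1\gamma(3),\qquad S(3)\le\lambda_3\nu,\qquad \eta:=\eta_0+\eta_1\le\mu_1\mu_2 .
\end{equation}
Then \eqref{e2} and \eqref{e3} give
\begin{align*}
\Xi&\le\lambda_2\nu+\eta\gamma(3)-\mu_1\Gamma_1(p)-\mu_2\Gamma_2(p),\\
\Xi&\le\lambda_3\nu-\gamma(3)+\Gamma_1(p)+\Gamma_2(p).
\end{align*}
Add $\eta$ times the second line to the first. The terms in $\gamma(3)$ cancel, and each $\Gamma_i(p)\ge0$ has coefficient $\eta-\mu_i\le0$. Hence
\begin{equation}\label{close}
(1+\eta)\,\Xi\le(\lambda_2+\eta\lambda_3)\,\nu .
\end{equation}
It remains to establish \eqref{need} with suitable constants.

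{\em Step 4: The relay's information.} Let $M$ be an observation with form $\Lambda_0-\Pi$. Let $B=\sqrt{1-4u}\,L+Z_B$, with $Z_B$ standard Gaussian and independent of $(X,M)$. The pair $(M,B)$ has form $L^2+\frac43T^2-\Pi\succeq(X_1+X_2)^2$. We may therefore realize the chain
\[
X\to(M,B)\to Y\to U
\]
without changing the law of $(X,Y,U)$. All further observations have fresh noise. For $\Lambda\succeq\Lambda_0$, put
\[
J(\Lambda):=\tfrac1nI\big(X;U,M,O(\Lambda-\Lambda_0)\big)\ge F(\Lambda).
\]
By Lemma \ref{concave}, $J$ is concave.

Realize $W_i$ as $(M,O(\Lambda_i(p,q)-\Lambda_0))$. Since $nr_i=I(X;U)-I(X_j;U)$ and $I(X_j;W_i)\le I(X_j;U)+I(X;W_i|U)$, we have
\begin{equation}\label{aux}
r_i+\tfrac1nI(X_j;W_i)\le J(\Lambda_i(p,q)).
\end{equation}

Next let $V=O((q-\frac43)T^2)$ and $Q=(U,M,V)$. Then
\[
I(Z_B;X,Q)=I(B;U|X,M)\le n\nu,\qquad I(X;Q,B)=nF(L^2+qT^2).
\]
Let $E$ be the error matrix given $(M,B,V)$. It is unchanged if $U$ is also given. For $0<c\le b<1-4u$, Lemma \ref{slack} yields
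\begin{equation}\label{J}
J\big((4u+c)L^2+qT^2\big)\le F(L^2+qT^2)+\frac{b\,\nu}{1-4u-b}-\frac{b-c}2E_{LL}.
\end{equation}

{\em Step 5: Proof of (a).} By \eqref{coord2}, the cross terms cancel in the weighted mean of the two forms:
\[
\sum_i\mu_i\Lambda_i(p,q)=\bar pL^2+qT^2,\qquad \bar p:=p+qt_1t_2\le13.5u .
\]
Combine \eqref{aux}, the concavity of $J$, and \eqref{J} with $c=b=\bar p-4u$. Since $u\le1.04/P\le0.0416$, we get
\[
S(q)\le\frac{9.5u}{1-13.5u}\,\nu\le\frac{23}P\,\nu,\qquad q=2,3 .
\]
Thus \eqref{need} holds with $\eta_1=0$ and $\lambda_2=\lambda_3=23/P$, and \eqref{close} proves (a).

{\em Step 6: Proof of (b).} Now $u\le0.001001$, and $r_2$ denotes $\frac1nI(X_2;Y|X_1)$. Steps 1--3 are unaffected by this change, and \eqref{aux} still holds for $i=1$. If $\mu_1=0$, the claim is $r_2\le\frac12C(P_2)$, which is immediate. So let $\mu_1>0$.

The form $\Lambda^+:=\Lambda_2(1+t_2^2,q)$ has the same coefficient of $x_2^2$ as $L^2+T^2$. Hence $nr_2=I(X_2;O(\Lambda^+-\Pi)|X_1)$. Since also $\Lambda^+\succeq\Lambda_2(p,q)$,
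\begin{equation}\label{aux2}
r_2+\tfrac1nI(X_1;W_2)\le F(\Lambda^+)\le J(\Lambda^+).
\end{equation}

For $q=3$, we have $\mu_1\Lambda_1(p,3)+\mu_2\Lambda^+=\bar pL^2+3T^2$, where $\bar p>4u$ and
\[
1-\bar p=\mu_1(1-p-t_1t_2-3t_1\tau)\ge\mu_1(1-19u).
\]
The argument of Step 5 gives $S(3)\le\lambda_3\nu$ with $\lambda_3=1.02/\mu_1$.

For $q=2$, we need a bound that stays finite as $\mu_1\to0$. Let $B'=O(\frac16L^2)$. Let $E'$ be the error matrix given $(U,M,B',V)$, and let $E''$ be the one given $(M,B,B',V)$. Write $F_2:=F(L^2+2T^2)$.

Apply Lemma \ref{concave} to $J$ at $(4u+\frac16)L^2+2T^2$, and then use \eqref{J} with $c=\frac16$ and $b=\frac13$. Also apply Lemma \ref{concave} to $F$ at $L^2+2T^2$. The results are
\begin{align*}
J(\Lambda_1(p,2))&\le F_2+0.51\nu-\tfrac1{12}E_{LL}-(\tfrac1{12}-6u)E'_{LL}+2t_1E'_{LT},\\
F(\Lambda^+)&\le F_2+\tfrac32t_2^2E_{LL}-2t_2E_{LT}.
\end{align*}
Using \eqref{aux}, \eqref{aux2}, $\mu_2t_2=\mu_1t_1$ and $\frac32t_1t_2\le u$, we find
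\begin{equation}\label{S2}
\frac{S(2)}{\mu_1}\le0.51\nu-(\tfrac1{12}-u)E_{LL}-(\tfrac1{12}-6u)E'_{LL}+2t_1(E'_{LT}-E_{LT}).
\end{equation}

Both $E-E''$ and $E'-E''$ are positive semidefinite, because $U$ is generated from $(M,B)$. Linear estimation from $(M,V)$ shows that $E_{TT},E'_{TT}\le\frac12$. With $\kappa:=\frac12-E''_{TT}\ge0$, it follows that
\[
|E_{LT}-E''_{LT}|\le\sqrt{\kappa E_{LL}},\qquad |E'_{LT}-E''_{LT}|\le\sqrt{\kappa E'_{LL}} .
\]
Consequently,
\begin{equation}\label{cross}
2t_1(E'_{LT}-E_{LT})\le\tfrac1{20}(E_{LL}+E'_{LL})+40t_1^2\kappa .
\end{equation}

To bound $\kappa$, let $V'=O(T^2)$. The definition of $\gamma$, the chain rule and the maximum entropy bound give
\begin{align*}
\tfrac12\log\tfrac32-\gamma(3)&\le\tfrac1nI(X;V'|M,B,V)\\
&\le\tfrac1nI(X;B'|M,B,V)+\tfrac1nI(X;V'|M,B,B',V)\\
&\le\tfrac1{12}E_{LL}+\tfrac12\log(\tfrac32-\kappa).
\end{align*}
Since $\frac12\log(\frac32-\kappa)\le\frac12\log\frac32-\kappa/3$, we get $\kappa\le3\gamma(3)+\frac14E_{LL}$.

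Insert this and \eqref{cross} into \eqref{S2}. The resulting coefficients of $E_{LL}$ and $E'_{LL}$ are at most $21u-\frac1{30}<0$. Therefore
\[
S(2)\le0.51\mu_1\nu+\eta_1\gamma(3),\qquad \eta_1:=120\mu_1t_1^2\le240u\,\mu_1\mu_2 .
\]
Thus \eqref{need} holds with $\eta\le253u\,\mu_1\mu_2\le0.26\mu_1\mu_2$. Finally, \eqref{close} gives $\Xi\le(0.51\mu_1+0.27\mu_2)\nu\le0.51\nu$. This completes the proof of Theorem \ref{up}.\hfill$\blacksquare$

\section{The Case of Arbitrary SNR}\label{sec:low}
Let $P_1=P_2=P$, and let $R^*(P)$ be the largest $R$ with $(R,R)\in\mathcal C$. By \eqref{ach}, a computable equal rate $\ell$ gives
\[
R^*(P)\ge\Psi(\ell):=\frac{\ell\,C(P)}{\ell+C(P)} .
\]
The decode-and-forward region \eqref{cut}--\eqref{df} gives $\Psi(\frac12C(2P))$, and the cut-set bound gives $\frac12C(P)$.

Time sharing between decode-and-forward and lattice coding \cite{WNPS}, with optimized powers, yields the least concave majorant $\ell_0(P)$ of $\max\{\frac12C(2P),\log(\frac12+P)\}$. It equals the first function for $P\le(e-1)/2$ and the second for $P\ge e-\frac12$, and it is linear in between. Theorem \ref{cap} shows that $R^*(P)=\Psi(\ell_0(P))$ for $P\ge25$. This identity does not extend to all $P$.

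\begin{theorem}\label{low}
For every $P>0$,
\[
\Psi\big(\tfrac12C(2P)\big)<R^*(P)<\tfrac12C(P).
\]
Moreover, $R^*(P)>\Psi(\ell_0(P))$ for all $P<e-\frac12$.
\end{theorem}

\begin{IEEEproof}
{\em Code construction:} We superimpose a linearly coded layer on Gaussian codebooks, in the spirit of \cite{ZV}. The added layer consists of pulses that lie below the sparse detection threshold \cite{DJ} until the Gaussian layer has been removed.

Group the real channel uses into blocks of prime length $m$, with standard basis $(e_w)_{w\in\mathbb F_m}$. In each block, terminal $i$ sends
\[
X_i=G_i+Ae_{w_i},\qquad A^2=2(1+P)\log m .
\]
Here $G_i$ comes from a Gaussian codebook of variance $P-A^2/m$. The symbols $w_1,w_2$ come from a common linear code over $\mathbb F_m$ with independent uniform dithers.

The relay first decodes both Gaussian codewords, treating the pulses as noise. This permits the equal rate $\frac12I(G_1,G_2;Y)$ per block. It then forms $Y'=Y-G_1-G_2$ and decodes the sum of the linear codewords, which permits the rate $\log m-H(w_1+w_2|Y')$ \cite{NG07}. The decoded triple is one-to-one in each terminal's message. The dithers can be fixed afterwards by averaging.

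{\em Rate analysis:} The output $Y'$ depends on $(w_1,w_2)$ only through the unordered pair. Hence $I(w_1,w_2;Y')\le2\log m-(1-\frac1m)\log2$. By the chain rule, twice the computable rate per block is at least
\begin{equation}\label{ppm}
I(X;Y)+(1-\tfrac1m)\log2-2H(w_1+w_2|Y').
\end{equation}
Thresholding the coordinates of $Y'$ at $\sqrt{(2+P)\log m}$ finds the set $\{w_1,w_2\}$ with error probability polynomially small in $m$. By Fano's inequality, the last term of \eqref{ppm} tends to zero.

Put $\sigma^2=1+2P-2A^2/m$, and let $D_m$ be the divergence of $Y$ from $\N(0,\sigma^2I)$. Since $|e_{w_1}+e_{w_2}|^2\ge2$,
\[
I(X;Y)\ge\tfrac m2\log\sigma^2+A^2/\sigma^2-D_m\ge\tfrac m2\log(1+2P)-D_m .
\]
Let $a=A^2/(2\sigma^2)$. For some $\varepsilon\in(0,1)$ and all large $m$, we have $a\le(1-\varepsilon)\log m$. The likelihood ratio defining $D_m$ is at most $(\sum_w\zeta_w)^2$, where $\zeta_w=m^{-1}\exp(AY_w/\sigma^2-a)$. The terms with $w\notin\{w_1,w_2\}$ have total mean at most one. Jensen's inequality therefore gives $D_m\le4\,\Ex\log(1+\zeta_{w_1})$.

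Given $w_1\ne w_2$, we have $\zeta_{w_1}=m^{-1}\exp(a+\sqrt{2a}\,\xi)$ with $\xi$ standard normal. Its $\varepsilon$th moment is $m^{-\varepsilon}e^{a\varepsilon(1+\varepsilon)}\le m^{-\varepsilon^3}$, and $\log(1+\zeta)\le\zeta^\varepsilon/\varepsilon$. The event $w_1=w_2$ contributes $O(m^{-1}\log m)$. Hence $D_m\to0$.

By \eqref{ppm}, the equal rate $\frac12C(2P)+(\log2-o(1))/m$ per complex use is computable. For large $m$, this proves the first strict inequality. Time sharing this scheme at power $(e-1)/2$ with the lattice scheme at power $e-\frac12$ then improves on the linear part of $\ell_0$, which proves the last claim.

{\em Converse:} Suppose that $R^*(P)=\frac12C(P)$. Take a sequence of codes approaching this rate, and let $U=U_1$, which has the same conditional law as $U_2$. By \eqref{cut} and \eqref{down}, $\Delta\to\frac12$, $r_i\to\frac12C(P)$ and $\nu\to0$. Since $I(X_i;X_i+Z')\ge nr_i$, it follows that $\Ex|X_i|^2/n\to P$ and that $X_i+Z'$ has divergence $o(n)$ from $\N(0,(1+P)I)$.

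Fix $t>0$ so small that $\alpha=1-2t>0$ and $\beta=1+t$ satisfy $\beta^2\le\alpha^2(1+P)$. Let $W_i=O((\alpha X_i+\beta X_j)^2)$. We first show that $W_i$ has nearly Gaussian entropy, by a transport argument in the spirit of \cite{PW}.

Let $G\sim\N(0,(1+P)I)$ be fresh. The vector $\alpha G+\beta X_j$ is distributed as $\beta(X_j+Z')$ plus independent Gaussian noise. It therefore has divergence $o(n)$ from $\N(0,(\alpha^2(1+P)+\beta^2P)I)$. By Talagrand's inequality, its squared $W_2$ distance from $\alpha(X_i+Z')+\beta X_j$ is $o(n)$. Lemma \ref{shift} with $v=1-\alpha^2$ shows that $W_i$ has divergence $o(n)$ from $\N(0,(1+\alpha^2P+\beta^2P)I)$. The second moments agree asymptotically, so
\[
\tfrac1nI(X_j;W_i)\ge\tfrac12C\Big(\frac{\beta^2P}{1+\alpha^2P}\Big)-o(1).
\]

As in \eqref{aux}, $nr_i+I(X_j;W_i)\le I(X;U,W_i)$. The mean of the forms of $W_1$ and $W_2$ is
\[
(1-t/2)^2(X_1+X_2)^2+(3t/2)^2(X_1-X_2)^2 .
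\]
Apply Lemma \ref{concave}, and then Lemma \ref{slack} with $B=Y$, $c=b=(1-t/2)^2$, and $Q$ consisting of $U$ and the observation of $X_1-X_2$. The maximum entropy bound and $\nu\to0$ then give
\[
C(P)+C\Big(\frac{\beta^2P}{1+\alpha^2P}\Big)\le C(2P)+C(\tfrac92Pt^2).
\]
The two sides agree at $t=0$. There the left side has positive derivative in $t$ and the right side has derivative zero. This is a contradiction for small $t$.
\end{IEEEproof}

{\em Remark:} For equal links, the lattice formula of Theorem \ref{cap} holds for $P\ge25$ and fails for $P<e-\frac12$. We have not optimized the constants $25$ and $1000$, and the exact threshold remains open.

\end{document}
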